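\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\mindeg}{mindeg}
\DeclareMathOperator{\maxdeg}{maxdeg}
\DeclareMathOperator{\lk}{lk}
\newcommand{\F}{\mathbb{F}_3}

\title{Counterexamples to the satellite crossing number conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using Ito's defect of a pair of spanning surfaces, we construct prime knots $K$ such that, for every $k\geq 2$, some $k$-strand cable of $K$ has crossing number less than $k^2c(K)$. This disproves the satellite crossing number conjecture, and the conjecture of Freedman and He that the asymptotic crossing number equals the crossing number.
\end{abstract}

\maketitle

\section{Introduction}

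Let $c(K)$ be the crossing number of a knot $K$. By joining $k$ parallel copies of a minimal diagram, one draws a $k$-strand cable of $K$ with $k^2c(K)+k-1$ crossings. For adequate knots, which include alternating knots, Kalfagianni and McConkey showed that the leading term cannot be improved. Their proof builds on work of Kalfagianni and Lee \cite{kl}.

\begin{theorem}[\cite{km}]
\label{theorem:KM}
If $K$ is a non-trivial adequate knot and $k\geq 2$, then every $k$-strand cable knot of $K$ has crossing number greater than $k^2c(K)$.
\end{theorem}

The \emph{satellite crossing number conjecture} asserts that $c(S)\geq k^2c(K)$ for every knot $K$ and every satellite $S$ of $K$ with wrapping number $k$ (see \cite{htw,bm}). A weaker conjecture, due to Freedman and He \cite{fh} (see also \cite{ki}), is that $c(K)$ equals the \emph{asymptotic crossing number}
\[ ac(K)=\inf\{c(S)/k^2 \mid S \text{ is a satellite of } K \text{ with winding number } k\neq 0\}. \]
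For arbitrary knots, Freedman and He bounded $ac(K)$ from below in terms of the genus, and Lackenby \cite{la} proved $c(S)\geq 10^{-13}c(K)$. See \cite{bm,ke} for recent work on crossing numbers of satellites.

We show that both conjectures are false, already for cables.

\begin{theorem}
\label{theorem:main}
For every positive integer $d$ there is a prime knot $K$ such that, for every $k\geq 2$, some $k$-strand cable knot $S$ of $K$ satisfies
\[ c(S)\leq k^2\bigl(c(K)-d\bigr). \]
In particular $ac(K)\leq c(K)-d$.
\end{theorem}

The saving arises as follows. Suppose that an arc $\alpha$ of a knot diagram crosses itself once, and that it can be moved across a disk to an arc $\beta$ which also crosses itself once. Suppose that the two arcs do not cross each other, and that they cross the rest of the diagram equally often. Moving the knot from $\alpha$ to $\beta$ gains nothing. A cable, however, can send half of its strands along $\alpha$ and half along $\beta$. This replaces $k^2$ crossings by about $k^2/2$.

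The difficulty is to find such an arc in a \emph{minimal} diagram. By Theorem \ref{theorem:KM} the knots we want cannot be adequate, so the usual criterion for minimality is not available. For links one can use linking numbers instead. Following de Mesmay, Schaefer and Sedgwick \cite{mss}, we imitate a weighted graph by a link with many parallel components, and we bound its crossing number by selecting one component from each parallel family. Our graph is a light graph drawn over a heavy planar one, as in \cite{cm}.

The next theorem takes us from links to knots. The \emph{linking graph} of a link has the components as vertices, two of them being adjacent if their linking number is non-zero.

\begin{theorem}
\label{theorem:extend}
Let $D_0$ be a minimal diagram of an oriented link $L_0$ with at least three components. Assume that all components are unknotted and that the linking graph is $2$-connected. Let $x_1,\ldots,x_m$ be crossings which, regarded as edges between components, form a spanning tree. Then one can replace each $x_i$ by an oriented tangle diagram so that the result is a minimal diagram of a prime knot.
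\end{theorem}

The proof of Theorem \ref{theorem:extend} rests on an idea of Ito \cite{it}, who extended the characterization of alternating knots by Greene \cite{gr} and Howie \cite{ho}. Write $\sigma(S)$ for the signature of the Gordon--Litherland pairing \cite{gl} of a spanning surface $S$. Ito measures a pair of spanning surfaces by its \emph{defect}
\[ b_1(B)+b_1(W)-|\sigma(W)-\sigma(B)|. \]
He shows that the checkerboard surfaces of a cellular alternating diagram on a surface of genus $g$ have defect $2g$.

We apply this to an unknown minimal diagram, made alternating on its Turaev surface. For our knots the defect stays bounded while the crossing number grows. So both pairings are nearly definite, and the signature of the knot almost determines their ranks. We arrange that one pairing must then nearly vanish modulo $3$. This forces the diagram to display the tangles that we inserted, and we can cut it there to recover a diagram of $L_0$.

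\section{Proofs}

For a knot $K$ let $V_K$ be its Jones polynomial, let $\Sigma(K)$ be its double branched cover, and put $\nu(K)=\dim H_1(\Sigma(K);\F)$. The Fox $3$-colorings of $K$ form a vector space of dimension $\nu(K)+1$. In our convention positive knots have negative signature.

Let $D$ be a diagram of $K$ with $c$ crossings, of which $c_+$ are positive and $c_-$ are negative. Turaev's construction \cite{tu,dfkls} gives a cellular alternating diagram of $K$, with the same crossings and edges, on a closed surface $F\subset S^3$. Let $g$ be the genus of $F$. The checkerboard surfaces $B$ and $W$ are the all-$A$ and all-$B$ state surfaces of $D$.

Let $H\subset F$ be the graph with a vertex in each region belonging to $W$ and an edge through each crossing. A \emph{corner} of $H$ is a pair of consecutive half-edges at a vertex. The corners correspond to the edges of $D$.

The first lemma collects known facts. Compare \cite{dl} for the use of the signature on Turaev surfaces.

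\begin{lemma}
\label{lemma:surfaces}
With this notation the following hold.
\begin{enumerate}
\item[(i)] $b_1(B)+b_1(W)=c+2g$ and $\bigl(b_1(B)+\sigma(B)\bigr)+\bigl(b_1(W)-\sigma(W)\bigr)=2g$.
\item[(ii)] $\sigma(B)=\sigma(K)-c_-$ and $\sigma(W)=\sigma(K)+c_+$.
\item[(iii)] $2\mindeg V_K\geq b_1(B)-3c_-$ and $2\maxdeg V_K\leq 3c_+-b_1(W)$.
\item[(iv)] $H$ has $b_1(B)+1-2g$ vertices, and its Laplacian has rank at most $b_1(B)-\nu(K)$ over $\F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i): This is Ito's computation of the defect \cite[Lemma 1]{it}.

(ii): This is the signature formula of \cite{gl}, since $B$ and $W$ have boundary slopes $-2c_-$ and $2c_+$.

(iii): Let $s_A=c+1-b_1(B)$ and $s_B=c+1-b_1(W)$ be the numbers of state circles. The degrees in the Kauffman bracket of $D$ lie between $-c-2s_B+2$ and $c+2s_A-2$ \cite{ka}. Normalizing by the writhe gives (iii).

(iv): The number of vertices is $s_B$, which is $b_1(B)+1-2g$ by (i). The boundaries of the regions belonging to $W$ give curves on $B$. Their pairings are computed crossing by crossing, as for the Goeritz matrix. All crossings on $F$ have the same type, so the resulting matrix is the Laplacian of $H$ up to sign. The pairing of $B$ presents $H_1(\Sigma(K))$ \cite{gl}, so its rank over $\F$ is $b_1(B)-\nu(K)$.
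\end{proof}

We write $[0]$ and $[\infty]$ for the tangles made of two horizontal and two vertical arcs. A \emph{column} is a rational tangle whose slope has denominator $3$. A \emph{string of length $l$} is a horizontal sum of $l$ columns.

To \emph{cut} a column is to replace it by $[\infty]$. A $3$-coloring of a column gives one color to the two left ends and one to the two right ends, and any two such colors extend uniquely. So cutting does not change the space of $3$-colorings. In particular, the colorings of a string of length $l$ that vanish at its four ends form a space of dimension $l-1$.

A column is \emph{visible} in a diagram if a disk meets the diagram in a $3$-crossing picture of it, of slope $\pm1/3$ or $\pm2/3$ after a rotation. A \emph{visible pair} is a disk meeting the diagram in a string of two visible columns.

\begin{lemma}
\label{lemma:visible}
For every $C$ there is $C'$ with the following property. Let $K$ be a prime knot, put $\nu=\nu(K)$, and assume
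\[ c(K)\leq 3\nu+C,\quad \sigma(K)\geq-\nu-C,\quad \mindeg V_K\leq \tfrac12\nu+C,\quad \maxdeg V_K\geq\tfrac72\nu-C. \]
Then every minimal diagram $D$ of $K$ contains at least $\nu/2-C'$ disjoint visible pairs.
\end{lemma}

\begin{proof}
Here $O(1)$ denotes a quantity bounded in terms of $C$. We may assume that $\nu$ is large. Since $K$ is prime and $D$ is minimal, every non-empty proper set of crossings is joined to its complement by at least four edges.

\emph{Step 1: the Laplacian has bounded rank.} By Lemma \ref{lemma:surfaces} (i) and (iii), the span of $V_K$ is at most $c-g$. Hence $g=O(1)$. Since $b_1(W)\geq\sigma(W)$, (ii) and (iii) give
\[ c_+\geq\maxdeg V_K+\tfrac12\sigma(K)\geq 3\nu-O(1), \]
so $c_-=O(1)$. Both summands of the defect in (i) are non-negative. Therefore
\[ b_1(B)\leq-\sigma(B)+2g=-\sigma(K)+c_-+2g\leq\nu+O(1). \]
By (iv), $H$ has at least $\nu-O(1)$ vertices, and its Laplacian has rank $O(1)$ over $\F$.

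\emph{Step 2: $H$ is nearly a tripled tree.} Regard the Laplacian as a bilinear form $Q$ on $\F$-valued functions on the vertices. Call two distinct vertices \emph{neighbors} if the number of edges between them is not divisible by $3$.

If $Q\neq0$, some vertices have neighbors. By Euler's formula on $F$, one of them, say $v$, has at most $6+6g$ neighbors. Contract one edge from $v$ to each neighbor. This restricts $Q$ to a subspace on which the non-zero functional $Q(1_v,\cdot)$ vanishes, so the rank drops.

After $O(1)$ contractions we reach $Q=0$, and all multiplicities are divisible by $3$. Choose a spanning tree, keep three parallel edges for each of its edges, and delete all other edges. We get a graph $H'\subset F$ whose edges form $t\geq\nu-O(1)$ \emph{triples}. Only $c-3t=O(1)$ edges have been contracted or deleted.

\emph{Step 3: most triples are visible columns.} A regular neighborhood of $H'$ has Euler characteristic $1-2t$ and genus at most $g$. So it has at least $2t+1-2g$ boundary circles. Each circle gives a closed walk in the tree, which must turn back at least twice. Hence at least $4t-4g$ corners of $H'$ have both half-edges in the same triple.

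A contraction or deletion creates at most two new corners. So at least $4t-O(1)$ edges of $D$ have both ends in the same triple of crossings. A triple spans at most four edges of $D$, because at least four edges leave it. Thus all but $O(1)$ triples span exactly four edges.

Consider such a triple. Its subgraph is connected, since otherwise at least eight edges would leave it. A face of this subgraph that contains a crossing receives at least four edges. So the rest of $D$ lies in one face, and the triple forms a tangle in a disk. These disks can be taken disjoint.

Two of the three crossings are joined by a double edge, which bounds a bigon by the same argument. The third crossing is attached to two adjacent ends of this bigon. After a rotation, the tangle is a sum of a tangle of slope $\pm2$ or $\pm1/2$ and one of slope $\pm1$. The two signs agree because $D$ is minimal. Rotating once more, we see a visible column.

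\emph{Step 4: most columns are adjacent.} We now have $\nu+O(1)$ disjoint visible columns, containing all but $O(1)$ crossings. Cut all of them. The new diagram has $O(1)$ crossings, and its space of colorings has dimension $\nu+1$. So it contains at least $\nu-O(1)$ circles without crossings.

Each of these circles runs along at least two of the $2\nu+O(1)$ arcs created by cutting, because no edge joins two ends of one column. So all but $O(1)$ of them run along exactly two. Such a circle comes from two edges joining the left or right side of one column to the left or right side of another. These edges bound a face of $D$, again by edge-connectivity, so the two columns form a visible pair.

We have found $\nu-O(1)$ visible pairs, and each column lies in at most two. They arrange the columns into paths, or into a single cycle exhausting $D$. Taking every second pair proves the lemma.
\end{proof}

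Give the arcs of a string $E$ of length $l\geq2$ the cone angle $\pi$. Then $E$ is a Seifert fibered orbifold. Its base is a disk bounded by one boundary arc and one mirror arc, and the mirror arc carries $l$ corner reflectors of order $3$. The columns are fibered neighborhoods of the corners, and the fiber has slope $\infty$.

The base has negative Euler characteristic. By the work of Bonahon and Siebenmann \cite{bs1,bs2}, the fibration is therefore unique up to isotopy, and every system of essential annuli and incompressible four-punctured spheres is isotopic to a vertical one. We use this in the following form.

\begin{lemma}[\cite{bs1,bs2}]
\label{lemma:BS}
Let $(E,T)$ be a string of length at least two.
\begin{enumerate}
\item[(i)] An annulus in $E\setminus T$ whose boundary curves each split the four ends into two pairs is boundary parallel.
\item[(ii)] Suppose that disjoint balls in the interior of $E$ meet $T$ in strings of length two and have incompressible boundaries in $E\setminus T$. Then an isotopy of $(E,T)$ fixed on $\partial E$ takes all their columns to distinct columns of $E$, and takes the slopes $\infty$ to the slopes $\infty$.
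\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{theorem:extend}]
Draw a small oriented circle around each $x_i$, and make its four crossings positive. We call these circles \emph{connectors}. The new link $L$ still has unknotted components and a $2$-connected linking graph. On each connector, mark one crossing with each of the two components that it meets. The $n=2m$ marked crossings form a spanning tree on the components of $L$.

View each marked crossing with both strands running from left to right, and choose the sign of slopes so that it has slope $1$. For even $r\geq4$, replace each marked crossing by a string of $r$ columns of slope $1/3$. All $3r$ crossings of this string are positive, and they are crossings between its two strands. Since $r$ is even, the string joins its ends as $[0]$ does. So we get a diagram $D_r$ of an oriented knot $K_r$, with
\[ c(D_r)=c(D_0)+n(3r+1). \]
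Let $E_1,\ldots,E_n$ be the balls containing the strings, and let $E$ be their union. We show that $D_r$ is minimal for large $r$. From now on $O(1)$ is independent of $r$.

\begin{claim}
\label{claim:prime}
$K_r$ is prime, and $\partial E$ is incompressible in its complement.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:prime}]
Outside $E$ the knot agrees with $L$. Suppose that a sphere outside $E$ meets $L$ in two points, necessarily on one component $P$. By $2$-connectivity, all other components lie on one side of the sphere. The other side contains no $E_i$, since each $E_i$ meets two components. As $P$ is unknotted, that side is a ball containing just an unknotted arc.

Suppose that $\partial E_i$ has a compressing disk outside $E$. Together with half of $\partial E_i$ it forms a sphere as above. The resulting arc closes one strand of $L\cap E_i$ to a component of $L$. This component lies in a ball that meets only one other component, which contradicts $2$-connectivity.

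The double branched cover of each $E_i$ is Seifert fibered over a disk with $r$ exceptional fibers. It is irreducible with incompressible boundary, so $E_i$ contains neither a local knot nor a compressing disk. The usual innermost disk argument (compare \cite{li}) now moves any sphere meeting $K_r$ twice off $\partial E$, and shows that it is trivial.
\end{proof}

\begin{claim}
\label{claim:invariants}
$\nu(K_r)=nr+O(1)$, and $K_r$ satisfies the assumptions of Lemma \ref{lemma:visible} with $C$ independent of $r$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:invariants}]
Cutting all columns gives a fixed diagram together with $n(r-1)$ circles. So $\nu(K_r)=nr+O(1)$. The diagram $D_r$ has $3nr+O(1)$ crossings and $2nr+O(1)$ Seifert circles. So $c(K_r)\leq3nr+O(1)$ and $|\sigma(K_r)|\leq nr+O(1)$.

Put $\delta=-A^2-A^{-2}$. The bracket of one column is $f\,[0]+A^{-3}[\infty]$, where $f=A^7-A^3+A^{-1}$. Put $\lambda=f+\delta A^{-3}=A^7-A^3-A^{-5}$. Then the bracket of a string of length $r$ is
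\[ f^r[0]+\delta^{-1}(\lambda^r-f^r)[\infty]. \]
For a set $I$ of marked crossings, let $D^I$ be the diagram with $[0]$ at the crossings in $I$ and $[\infty]$ at the other marked crossings. With $\theta=f/\lambda$ we get
\[ \langle D_r\rangle=\delta^{-n}\lambda^{nr}\,\Phi(\theta^r),\qquad \Phi(X)=\sum_I(\delta X)^{|I|}(1-X)^{n-|I|}\langle D^I\rangle. \]
The polynomial $\Phi$ does not depend on $r$. Moreover $\Phi(0)=\langle D^\emptyset\rangle\neq0$, since the bracket of a link never vanishes.

As a power series in $A$, $\theta$ begins with $-A^4$. So for large $r$ the lowest term of $\Phi(\theta^r)$ is that of $\Phi(0)$. Hence $\mindeg\langle D_r\rangle=-5nr+O(1)$.

As a power series in $A^{-1}$, $\theta$ begins with $1$. So each coefficient of $\Phi(\theta^r)$ is a polynomial in $r$. These polynomials are not all zero, because $\Phi$ cannot have the infinitely many roots $\theta^r$. So one fixed coefficient is non-zero for all large $r$. Hence $\maxdeg\langle D_r\rangle=7nr+O(1)$.

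The writhe of $D_r$ is $3nr+O(1)$. So the extreme degrees of $V_{K_r}$ are $\frac12nr+O(1)$ and $\frac72nr+O(1)$.
\end{proof}

Let $D$ be any minimal diagram of $K_r$.

\begin{claim}
\label{claim:locate}
For large $r$ there are $n$ disjoint visible columns in $D$ and an isotopy of $(S^3,K_r)$ that takes the $i$-th of them to a column of $E_i$, respecting the slope $\infty$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:locate}]
By Lemma \ref{lemma:visible}, $D$ has $nr/2-O(1)$ disjoint visible pairs. Let $N_1,N_2,\ldots$ be the corresponding balls, and let $N$ be their union.

Each $\partial N_j$ is incompressible. Indeed, $\Sigma(K_r)$ is irreducible because $K_r$ is prime \cite{kt}. The preimage $\widetilde N_j$ of $N_j$ has incompressible torus boundary, and $\dim H_1(\widetilde N_j;\F)=2$. If this torus were compressible from outside, then either it would bound a solid torus outside, or $\widetilde N_j$ would lie in a ball. The first case gives $\nu(K_r)\leq2$. The second makes $\widetilde N_j$ a knot exterior. Both are impossible.

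Isotope $N$ in $(S^3,K_r)$ so that $\partial N\cap\partial E$ has the least number of curves. By incompressibility and primeness, no curve bounds a disk with at most one puncture in either surface. So the curves cut each $\partial E_i$ that they meet into annuli and two twice-punctured disks. By Lemma \ref{lemma:BS} (i) and minimality, none of the annuli lies in $N$. Thus each $N_j$ whose boundary meets $\partial E$ contains one of these disks. There are at most $2n$ such $N_j$.

Counting colorings that vanish at the ends shows that no $N_j$ contains an $E_i$. So each remaining $N_j$ lies inside some $E_i$ or outside $E$. If $w$ of them lie outside $E$, the colorings supported in these balls and in the $E_i$ give $n(r-1)+w\leq\nu(K_r)+1$. Hence $w=O(1)$.

So $nr/2-O(1)$ of the $N_j$ lie inside $E$. By Lemma \ref{lemma:BS} (ii), each $E_i$ contains at most $r/2$ of them. For large $r$, each $E_i$ therefore contains at least one, and Lemma \ref{lemma:BS} (ii) gives the isotopy.
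\end{proof}

Consider the $i$-th visible column. Since the slopes $\infty$ agree, the integer tangle $[a]$ in the coordinates of $D$ is the tangle $[\pm a+a_0]$ in the coordinates of $E_i$, for some integer $a_0$. The distance between slopes does not depend on coordinates. Comparing the column with $[0]$, we find $|3a_0-1|\in\{1,2\}$, so $a_0\in\{0,1\}$.

If $a_0=0$, replace the column in $D$ by $[0]$. This removes three crossings, and puts the tangle $[j_i]$ with $j_i=0$ in $E_i$. If $a_0=1$, replace the column by the single crossing that corresponds to $[j_i]$ with $j_i=2$ in $E_i$. This removes two crossings.

Doing this for every $i$ gives a diagram $D^*$. Its link is obtained from $L$ by replacing the $i$-th marked crossing with $r-1$ columns and $j_i$ horizontal twists. This tangle joins its ends as a crossing does, and each of its strands is unknotted. So deleting the connectors leaves $L_0$. The connector and the component of $L_0$ that pass through $E_i$ have
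\[ 2\lk=1+3(r-1)+j_i, \]
and $D^*$ has at least this many crossings between them. With the removed crossings, this accounts for at least $3r+1$ crossings of $D$ for each $i$. These sets of crossings are disjoint, and $D^*$ has at least $c(L_0)$ further crossings not involving connectors. Therefore $c(D)\geq c(D_0)+n(3r+1)=c(D_r)$.
\end{proof}

Next we construct a link with a movable arc. Let $G_0$ be the plane graph drawn with solid black lines in Figure \ref{fig:graph}, together with a vertex $o$ outside that is joined to all eight vertices of the outer cycle. We give its edges the following weights.
\begin{itemize}
\item Weight $3$: $a_+a_-$, $a_\pm b$, $bm$ and $me$.
\item Weight $5$: $a_\pm z_\pm$.
\item Weight $12$: the edges of the paths $bs_\pm u_\pm t_\pm e_\pm$, the edges $u_\pm m$, the edges of the outer cycle $ql_+z_+e_+ee_-z_-l_-$, and the edges at $o$.
\end{itemize}
The graph $G_0$ is a subdivision of a $3$-connected graph, so by Whitney's theorem its embedding in $S^2$ is unique. Its faces not incident to $o$ are $\Lambda$, $Z$, $U_\pm$, $S_\pm$ and $T_\pm$, where $Z$ is the triangle $a_+ba_-$, $S_\pm$ is bounded by $bs_\pm u_\pm m$, and $T_\pm$ is bounded by $mu_\pm t_\pm e_\pm e$.

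Let $G$ be obtained from $G_0$ by adding a vertex $p$, four \emph{legs} $pl_\pm$ and $pe_\pm$, and two \emph{rails} $s_+s_-$ and $t_+t_-$.

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[scale=0.95,font=\scriptsize]
\foreach \s/\g in {1/+,-1/-}{
 \draw[line width=1.4pt] (-5,0)--(-5,2*\s)--(-2,4*\s)--(8,4*\s)--(8,0);
 \draw[line width=1.4pt] (2,0)--(4,\s)--(6,\s)--(8,4*\s) (5,\s)--(5,0);
 \draw[line width=0.8pt] (-1,1.5*\s)--(-2,4*\s);
 \draw (-1,0)--(-1,1.5*\s)--(2,0);
 \draw[dashed] (-5,2*\s)--(0,0)--(8,4*\s) (4,\s)--(4,0) (6,\s)--(6,0);
 \foreach \x/\y in {-5/2,-2/4,8/4,-1/1.5,4/1,5/1,6/1}
   {\fill (\x,\y*\s) circle (2pt);}
 \node at (-5.3,2*\s) {$l_{\g}$};
 \node at (-2,4.25*\s) {$z_{\g}$};
 \node at (8.35,4*\s) {$e_{\g}$};
 \node at (-1.35,1.5*\s) {$a_{\g}$};
 \node at (4.1,1.22*\s) {$s_{\g}$};
 \node at (5,1.22*\s) {$u_{\g}$};
 \node at (5.85,1.22*\s) {$t_{\g}$};
 \node at (2.5,3.2*\s) {$U_{\g}$};
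 \node at (4.5,0.7*\s) {$S_{\g}$};
 \node at (7.5,1.8*\s) {$T_{\g}$};
}
\draw (2,0)--(8,0);
\foreach \x in {-5,0,2,5,8} {\fill (\x,0) circle (2pt);}
\node at (-5.3,0) {$q$};
\node at (0,-0.3) {$p$};
\node at (2,-0.3) {$b$};
\node at (5.25,-0.2) {$m$};
\node at (8.3,0) {$e$};
\node at (-3,-2.2) {$\Lambda$};
\node at (-0.55,-0.8) {$Z$};
\draw[red,thick,rounded corners=2pt] (-0.4,0)--(0.5,0)--(1,0.1)--(4,1.5)
 --(6.7,1.5)--(7,1)--(6.7,0.4)--(3.3,0.4)--(1,2.5)--(-2.5,2.5)
 --(-5,0.1)--(-1.5,0.1)--cycle;
\node[red] at (-0.2,2.75) {$J$};
\end{tikzpicture}
\caption{The graph $G$ without the vertex $o$, and the curve $J$ in red. Legs and rails are dashed. The $x$-axis is the line through $q,p,b,m,e$.}
\label{fig:graph}
\end{center}
\end{figure}

Put $M=100$, $N=2000$ and $h=2\cdot10^7$. Draw $h$ small concentric \emph{circles} around each vertex of $G$. Along each edge draw disjoint thin \emph{ovals} side by side. Use $wN$ ovals for an edge of weight $w$, use $2M$ ovals for each of $pe_\pm$, and use $M$ ovals for each other leg and each rail.

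An oval crosses each circle at either end of its edge twice, with linking number $\pm1$. The ovals of legs and rails pass over those of $G_0$. Apart from the part belonging to $o$ and its edges, we make the projection symmetric in the $x$-axis.

There is one more component $J$. Let $\gamma$ be the boundary of a rectangle in the vertical plane $y=0$, with lower side at height $2$ and upper side at height $4$. Its left side lies over $q$, and its right side lies between the rail $t_+t_-$ and the vertex $e$. Put
\[ J=\{(x,\varphi(x,z),z)\mid(x,z)\in\gamma\},\qquad \Omega=\{(x,y,z)\mid (x,z)\in\gamma,\ |y|\leq\varphi(x,z)\}, \]
where $\varphi\geq0$ is chosen so that $J$ projects as in Figure \ref{fig:graph}. The upper side of $J$ runs from $q$ through $p$, passes outside $s_+$ and $t_+$, and enters $T_+$. The lower side returns across both rails, crosses the upper side once, and then crosses $pe_+$, $a_+z_+$ and $pl_+$. The function $\varphi$ is small near $q$. It vanishes exactly on a short segment $\rho$ of the upper side that passes across the circles at $p$.

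We place the other components at the following heights, which keeps them disjoint from $\Omega$.
\begin{itemize}
\item The components belonging to $G_0$ lie near height $0$, except that the circles at $q$ rise to height $3$ near the $x$-axis on their right side.
\item One long side of each oval of a rail rises to height $1$, and the other to height $3$. They descend near $s_\pm$ or $t_\pm$, beyond the lower side of $\Omega$.
\item The circles at $p$ and the ovals of the legs lie near height $5$. The circles dip to height $3$ where they cross $\rho$ on their right side. The ovals descend near $l_\pm$ and $e_\pm$.
\end{itemize}
Call this link $L_G$ and its diagram $D_G$. The component $J$ has linking number $\pm1$ with the circles at $p$ and $q$ and with the ovals of the rails. Its other linking numbers are zero.

Let $\alpha$ be the closure of $J\setminus\rho$, and let $\beta$ be its reflection in the plane $y=0$. These two arcs bound a disk in $\Omega$. Each crosses itself once, they do not cross each other or $\rho$, and they cross the other components equally often.

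The \emph{excess} of a link diagram is its number of crossings minus $\sum2|\lk(P,P')|$, the sum being over unordered pairs of components. Each self-crossing contributes $1$ to the excess, and each pair of components contributes a non-negative even number.

In $D_G$, the legs and rails crossing $G_0$ contribute $4\cdot8M\cdot3N$. The curve $J$ crossing $G_0$ contributes $2(3+3+12+12+12+5)N$. Its crossings with the legs contribute $6M$, and its self-crossing contributes $1$. So the excess of $D_G$ is
\[ X=96MN+94N+6M+1. \]

\begin{lemma}
\label{lemma:link}
Every diagram of $L_G$ has excess at least $X$.
\end{lemma}

\begin{proof}
Suppose that some diagram has excess at most $X-1$. Choose at random one circle for each vertex and one oval for each edge, and keep $J$. Give each chosen curve a weight equal to the size of its family, so that $J$ has weight $1$. Multiply the contribution of a self-crossing by the weight of its curve, and that of a pair by the product of the two weights.

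The expected value of this weighted excess is at most $X-1$. Fix a choice for which it is at most $X-1$, and discard all other curves. We have
\[ X<h,\qquad X<9N^2,\qquad X<97MN,\qquad 6M<N. \]
By the first inequality, each circle is simple, meets each curve that it links exactly twice, and meets nothing else. By the second, the ovals of $G_0$ are pairwise disjoint.

For each vertex $v$, the graph $G-v$ is connected. So the circle of $v$ bounds a disk in $S^2$ containing no other circle. These disks are disjoint, and we collapse each to a point. An oval then becomes two paths between the ends of its edge. The curve $J$ passes once through each of $p$ and $q$, and through no other vertex.

A \emph{selection} is a choice of one of the two paths for each edge, where we erase any loops from the paths of $G_0$. Every selection embeds $G_0$ in $S^2$, with the faces named above. The \emph{length} of a curve is the total weight of the edges of $G_0$ that it crosses, counted with multiplicity.

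\begin{claim}
\label{claim:legs}
The crossings of legs and rails with $G_0$ contribute exactly $96MN$. In every selection $p$ lies in $Z$, and each leg and rail crosses $G_0$ just once, in the edge shown in Figure \ref{fig:graph}.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:legs}]
Each rail has length at least $3$, with equality only as shown. Add the lengths of the four legs, counting $pe_\pm$ twice. The sum is at least $18$ if $p\in Z$, with equality only as shown. It is at least $20$ if $p\in\Lambda$, at least $22$ if $p\in U_\pm$, and at least $24$ if $p$ lies in any other face.

So the total for legs and rails is at least $24$. The contribution to the weighted excess is at least $4MN$ times the average of this total over all selections. It is also a multiple of $MN$ less than $97MN$. So it equals $96MN$, and the total is $24$ in every selection.
\end{proof}

\begin{claim}
\label{claim:route}
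The crossings of $J$ with $G_0$ contribute exactly $94N$. In every selection there is a sign $\varepsilon$ such that $J$, suitably oriented, runs through $\Lambda$, $Z$, $U_\varepsilon$, then through $S_\varepsilon$ and $T_\varepsilon$ in some order, and then through $U_\varepsilon$ again. It crosses six different edges once each.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:route}]
We show that $J$ has length at least $47$, with equality only for these routes. Since $J$ meets the ovals of both rails, Claim \ref{claim:legs} shows that it meets $S_+\cup S_-$, $T_+\cup T_-$ and the complement of their union. The edges separating these three regions have weight $12$.

If $J$ crosses edges of weight $12$ at least four times, its length is at least $48$. Otherwise it consists of one arc in each region. The outside arc contains $p$, passes once through $q$, and crosses no edge of weight $12$. So it stays in $\Lambda$, $Z$ and $U_\pm$. It begins and ends in $U_+\cup U_-$, and it visits both $Z$ and $\Lambda$. Its length is therefore $3+3+5=11$ if it visits each of them once, passing directly from one to the other, and at least $12$ otherwise. Total length $47$ also requires that $J$ avoid $bm$ and $me$. This leaves only the stated routes.

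The contribution is at least $2N$ times the average length of $J$. By Claim \ref{claim:legs} it is a multiple of $N$ less than $95N$. The claim follows.
\end{proof}

\begin{claim}
\label{claim:order}
All chosen curves are simple, $J$ meets each of the others at most twice, and two ovals meet only if they meet in $D_G$. The curve $J$ meets the circle of $q$, the circle of $p$, the oval of $s_+s_-$ and the oval of $t_+t_-$ in this cyclic order.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:order}]
Fix a selection, and consider the closed curves $pe_+oe_-$ and $pl_+ol_-$. Take a path from $q$ that runs in $\Lambda$ beside $ql_+z_+$, follows $z_+a_+b$, and enters $S_\varepsilon$. By Claim \ref{claim:legs} it crosses each closed curve once. So each of them separates $q$ from $S_\varepsilon$, and must meet the connected set $J\setminus\{p\}$.

By Claim \ref{claim:route}, $J$ avoids the edges at $o$. So it meets the oval of $pe_+$ or $pe_-$, and the oval of $pl_+$ or $pl_-$. Two closed curves cross an even number of times, so these crossings contribute at least $4M+2M$.

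We have now accounted for $X-1$. So all our estimates are equalities, and nothing else contributes. This proves the first sentence.

Along the boundary of $U_\varepsilon$ one meets the faces $\Lambda$, $Z$, $S_\varepsilon$, $T_\varepsilon$ in this order. If $J$ visited $T_\varepsilon$ before $S_\varepsilon$, its two arcs in $U_\varepsilon$ would cross. Since $J$ is simple, it visits $S_\varepsilon$ first.
\end{proof}

In $D_G$, the curve $J$ meets the two rails in the opposite order. It remains to show that this order cannot change.

Let $\mathcal X$ consist of the chosen circles and ovals along the path $pl_+z_+a_+bs_+$, together with the oval of $s_+s_-$. Let $\mathcal Y$ consist of those along $qoe_+t_+$, together with the oval of $t_+t_-$. Both links have connected linking graphs, so they are non-split. Their projections are disjoint, both in $D_G$ and in the given diagram. So $\mathcal X\cup\mathcal Y$ has a splitting sphere, which is unique up to isotopy.

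This sphere expresses the link group as a free product. Taking the total linking number modulo $2$ on each factor gives a homomorphism
\[ \pi_1\bigl(S^3\setminus(\mathcal X\cup\mathcal Y)\bigr)\longrightarrow\langle\xi,\eta\mid\xi^2,\eta^2\rangle \]
whose kernel does not depend on the diagram. In either diagram, the image of $J$ is read off by writing $\xi$ when $J$ passes under $\mathcal X$ and $\eta$ when it passes under $\mathcal Y$.

In both diagrams, a component $P$ of $\mathcal X$ is a simple curve meeting $J$ at most twice, and $\mathcal Y$ lies on one side of $P$. So if $P$ meets $J$, one of the two arcs of $J$ between the crossings misses $\mathcal Y$. Thus $P$ contributes $\xi^{\lk(J,P)}$ at that place in the word. The same holds with $\mathcal X$ and $\mathcal Y$ exchanged.

Hence only the four curves that link $J$ matter. By Claim \ref{claim:order}, the given diagram yields $\eta\xi\xi\eta=1$. The diagram $D_G$ yields $\eta\xi\eta\xi\neq1$. This is a contradiction.
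\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
Place $4d$ translates of $D_G$ in a row, and switch all crossings in $2d$ of them. In every copy, orient $\rho$ in the positive $x$-direction. Join consecutive copies by two clasps in the unbounded face, using four different components.

The resulting link $L_0$ has unknotted components and a $2$-connected linking graph. Its diagram $D_0$ has excess $4dX$. By Lemma \ref{lemma:link}, applied to each copy, $D_0$ is minimal.

Choose a spanning tree of crossings of $D_0$. Use crossings between circles and ovals, crossings of the new clasps, and one crossing on each $\rho$. Theorem \ref{theorem:extend} gives a minimal diagram $D$ of a prime knot $K$. The inserted tangles miss the disks between the arcs $\alpha$ and $\beta$. So $D$ contains $4d$ arcs $\alpha$, each with its companion arc $\beta$.

Let $k\geq2$ and $j=\lfloor k/2\rfloor$. Take $k$ blackboard parallels of $D$. In each copy, let the $j$ strands on the left follow $\alpha$ and the other $k-j$ follow $\beta$, again as blackboard parallels. This replaces $k^2$ crossings by $j^2+(k-j)^2$, and does not change the number of other crossings. The new diagram has
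\[ k^2c(K)-8d\,j(k-j)\leq k^2c(K)-2d(k^2-1) \]
crossings.

We check that it represents $k$ parallel copies of $K$. Take the blackboard ribbon of $D$, and replace its part along each $\alpha$ by a slight widening of the disk between $\alpha$ and $\beta$. This is an embedded annulus whose core is isotopic to $K$.

Along $\alpha$, the blackboard framing differs from the framing of this annulus by some number $\tau$ of full twists. By reflection, the difference along $\beta$ is $-\tau$. In a copy with switched crossings, both numbers change sign. Half of the copies are switched, so the twists cancel on each of the two groups of strands. Hence the $k$ strands are isotopic to parallel curves on the annulus.

Finally, insert the braid $\sigma_1\cdots\sigma_{k-1}$ at a place where all $k$ strands run together. We get a $k$-strand cable knot $S$ of $K$ with
\[ c(S)\leq k^2c(K)-2d(k^2-1)+k-1\leq k^2\bigl(c(K)-d\bigr). \qedhere \]
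\end{proof}

\begin{remark}
The asymptotic crossing number can also be defined with two curves in a tubular neighborhood of $K$. One counts the crossings of the first over the second, and divides by the product of their winding numbers. Our knots are counterexamples for this version too. For even $k$, take $2k$ strands as above and assign them alternately to the two curves. Closing up costs $O(k)$ crossings, so the count is $k^2(c(K)-2d)+O(k)$.
\end{remark}

\begin{remark}
Our knots are very large, and we have not computed how large $r$ must be. The saving $d$ is tiny compared with $c(K)$. So Theorem \ref{theorem:main} does not decide whether $c(S)\geq c(K)$ for all satellites, or whether $ac(K)/c(K)$ has a positive lower bound.
\end{remark}

\end{document}
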